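\documentclass[twocolumn,aps,prl]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\begin{document}
\title{Superfluidity, the Mott transition, and boundary conditions in a chain of interacting bosons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the one-dimensional extended Bose-Hubbard model, with one boson per site, has a superfluid (SF) phase. For any $\eta>0$ and all sufficiently weak repulsions, the one-particle density matrix is bounded below by a multiple of $|x-y|^{-\eta}$, uniformly in the length $L$ of the chain, and the charge gap is at most of order $\ln L/L$. These bounds hold for all three boundary conditions for which different phase diagrams have been reported. Together with the known stability of the Mott insulator (MI), they show that the charge gap opens at a nonzero, finite repulsion. We obtain them by mapping the world lines exactly onto integer flows on a diluted square lattice and proving a Berezinskii-Kosterlitz-Thouless (BKT) bound for such flows.
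\end{abstract}
\maketitle

Cold bosons in an optical lattice can be driven from a superfluid (SF) to a Mott insulator (MI) by increasing their repulsion~\cite{fisher,greiner}. With dipolar atoms, density-wave (DW) and Haldane-insulator (HI) phases can occur as well~\cite{torre,berg}. The standard model for these phases is the extended Bose-Hubbard model (EBHM). In one dimension (1D), at unit filling, its phase diagram has been mapped out by bosonization~\cite{haldane,berg} and by the density-matrix renormalization group (DMRG)~\cite{kuhner,torre,kpmp,ejima}. In particular, Kurdestany, Pai, Mukerjee, and Pandit~\cite{kpmp} found, for chains of up to 300 sites, an SF phase bounded by transitions of the Berezinskii-Kosterlitz-Thouless (BKT) type. They also found that the extent of this phase depends on the boundary condition. Later numerical work has shown that edge effects can mimic superfluidity in an insulator~\cite{stumper} and shift apparent phase boundaries~\cite{jena}. Finite chains cannot, in any case, distinguish an SF from an insulator with a very small gap.

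We prove here that the SF phase exists, for each of the boundary conditions of Ref.~\cite{kpmp}. To our knowledge this has not been proved before at unit filling, even for the ordinary Bose-Hubbard chain. The MI phase is under rigorous control~\cite{yarotsky,dfpr}, and the SF-MI transition has been proved for the Gutzwiller mean-field functional~\cite{farhat}. However, the Lieb-Schultz-Mattis argument~\cite{yoa} gives no information at integer filling. The proofs of BKT phases in classical models~\cite{fs,lammers,el,ahps,deg} treat fluxes with even weights, whereas the flux of bosons in imaginary time cannot be negative. The recent proof of condensation in the dilute hard-sphere gas~\cite{openai} is three dimensional. Our argument has three steps. First, we show that poorly populated regions of space-time are sparse. Next, we convert the freedom to reconnect world lines into a model of integer flows. Finally, we prove a power-law lower bound for such flows, in a dependent random environment.

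We set the hopping amplitude to one, so that the Hamiltonian of the open chain is
\begin{align}
H={}&-\sum_{x=1}^{L-1}(a_x^\dagger a_{x+1}+h.c.)+\frac U2\sum_{x=1}^L n_x(n_x-1)\nonumber\\
&+V\sum_{x=1}^{L-1}n_xn_{x+1}-\mu_l n_1-\mu_r n_L ,
\end{align}
with $n_x=a_x^\dagger a_x$ and no cutoff on the occupancy. The boundary conditions of Ref.~\cite{kpmp} are BC1 ($N=L$ bosons), BC2 ($N=L+1$), both with $\mu_l=\mu_r=0$, and BC3 ($N=L$ and $\mu_r=-\mu_l=2$). We allow any $L\le N\le2L$ and $|\mu_l|,|\mu_r|\le2$. Let $E(n)$ be the ground-state energy of $n$ bosons, $E=E(N)$, and $\psi$ the $N$-boson ground state. The SF correlation function and the charge gap are
\begin{align*}
R_{SF}(x,y)&=\langle\psi|a_x^\dagger a_y|\psi\rangle,\\
G_L^{CG}&=E(N+1)+E(N-1)-2E(N).
\end{align*}

\medskip\noindent\textbf{Theorem.} \textit{For every $K\ge0$ and $0<\eta<1$ there is a $U_0>0$ with the following property. If $0<U<U_0$ and $0\le V\le KU$, there are positive constants $c,C,r_0$, independent of $L$ and of the boundary condition, such that, for all large $L$,}
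\begin{equation}
R_{SF}(x,y)\ge c\,|x-y|^{-\eta}
\label{eq:main1}
\end{equation}
\textit{whenever $x,y\in[L/3,2L/3]$ and $r_0\le|x-y|\le cL$, and}
\begin{equation}
G_L^{CG}\le C\,\frac{\ln L}{L}.
\label{eq:main2}
\end{equation}

Since $R_{SF}\ge0$, the $k=0$ momentum distribution $\sum_{x,y}R_{SF}/L$ grows at least as $L^{1-\eta}$. The second-moment correlation length $\xi_L$ of Ref.~\cite{kpmp} grows at least as $L^{1-\eta/2}$. The theorem covers the weak-coupling end of every ray $V=KU$, including the ray $V=0.9U$ studied there.

The existence of a transition follows. Consider an open chain whose onsite terms have a unique ground state and a gap of at least one. Reference~\cite{dfpr} proves that, under a sufficiently small, form-bounded, nearest-neighbor perturbation, the ground state remains unique and the gap is at least $1/2$ for all $L$. For BC1, the operator $(2/U)[H-(U/2+2V)\sum n_x]$ is, up to a constant, $\sum(n_x-1)^2$ plus such a perturbation, of size $O((1+V)/U)$. Its ground state has $N=L$ by continuity, so $G_L^{CG}\ge U/2$ when $(1+V)/U$ is small. Thus, on each ray $V=KU$ with small $K\ge0$,
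\[
0<U_c\equiv\inf\{U>0:\ \liminf_{L\to\infty}G_L^{CG}>0\}<\infty .
\]

We turn to the proof. The positive constants $c$ and $C$ may change from line to line; until the last step they depend only on $K$, unless a subscript says otherwise. The parameters introduced below are fixed in the order $p,M,\theta,n_0,\varepsilon,B$. We then take $U\le1$ small and, finally, $L$ large.

We add $2N$ to $H$, which does not change $G^{CG}_L$, and write $H=\sum_ih_i+\sum_{i<j}v(x_i-x_j)$. Here $v(0)=U$, $v(\pm1)=V$, and $h$ is the nonnegative Neumann Laplacian plus the end potentials $1-\mu_{l,r}$. We let $H$ act on labelled particles, with no symmetry imposed. By the Perron-Frobenius theorem, its ground state is still $\psi>0$. We write $N[f]=\sum_xf(x)n_x$ and $\Lambda=\lceil C_0U^{-1/2}\rceil$, with $C_0$ large and dependent only on $K$. For a nonempty set $S\subset[L/4,3L/4]$ we put $u(x)=\max_{y\in S}e^{-|x-y|/\Lambda}$.

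We begin with the cost of making the density too high or too low. Similar removal and insertion estimates are used in Ref.~\cite{openai}.

\medskip\noindent\textbf{Lemma 1.} \textit{For large $L$,}
\begin{equation}
H-E\ge\frac U8\sum_xu(x)n_x^2-CU\Lambda|S|.
\label{eq:high}
\end{equation}
\textit{If the points of $S$ are more than $5\Lambda$ apart, then also}
\begin{equation}
H-E\ge U\big(c\Lambda|S|-CN[u^2]\big).
\label{eq:low}
\end{equation}

\textit{Proof.} We first show that, for $0\le m\le N$ and $k\ge0$,
\begin{equation}
E(N-m+k)\ge E+Uk/13-CUm .
\label{eq:incr}
\end{equation}
Adding a particle in the lowest sine orbital that vanishes at $1$ and $L$ gives $E(n+1)-E(n)\le CU$ for $n<N$. Averaging $H$ over the choice of one omitted particle gives $(n-1)E(n)\ge nE(n-1)$, because $v\ge0$. So $E(n)/n$ is nondecreasing, and it suffices to check that $E/N\ge U/13$. Drop $V$, and drop enough bonds to split the interior of the chain into pairs of sites. Two particles on a pair have the energy $2+U/2-\sqrt{4+U^2/4}\ge U/3$. By the same monotonicity, $n$ particles on it have at least $U(n-1)/6$. At most three single sites remain, each with an energy of at least $Un/6-C_U$. Hence $E\ge U(N-L/2)/6-C_U$, and Eq.~(\ref{eq:incr}) follows.

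Given a function $\vartheta(x)$, a normalized $\Phi$, and a set $\cP$ of particles, which we call removed, let
\[
\Phi_\cP=\Phi\prod_{i\in\cP}\sin\vartheta(x_i)\prod_{i\notin\cP}\cos\vartheta(x_i).
\]
Summation over $\cP$ multiplies each hopping element by $\cos[\vartheta(x)-\vartheta(y)]$. This gives the usual localization bound
\begin{equation}
\sum_\cP\langle\Phi_\cP|H|\Phi_\cP\rangle\le\Big\langle H+\sum_{|x-y|=1}\frac{[\vartheta(x)-\vartheta(y)]^2}{2}n_x\Big\rangle_\Phi .
\label{eq:ims}
\end{equation}

Take $\sin^2\vartheta=u/2$. The last term is then at most $C\Lambda^{-2}N[u]\le CUN[u]$. The remaining particles have an energy of at least $E-CU|\cP|$, and $|\cP|$ averages to $N[u]/2$. Onsite pairs that contain a removed particle contribute at least $(U/4)\sum u\,n_x(n_x-1)$. The end potentials of the removed particles contribute at least $-Ne^{-L/5\Lambda}\ge-U\Lambda$. Completing the square in $n_x$, and using $\sum u\le C\Lambda|S|$, gives Eq.~(\ref{eq:high}).

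For Eq.~(\ref{eq:low}), let $\vartheta=\pi/2$ within a distance $\Lambda$ of $S$, and let it fall linearly to zero at the distance $2\Lambda-1$. The removed particles have nonnegative energy. Around each $y\in S$, insert $k=\lfloor c'\Lambda\rfloor$ new particles in the lowest sine orbital that vanishes at $y\pm\Lambda$. They do not interact with the remaining particles. They cost $Ck/\Lambda^2+CUk^2/\Lambda\le Uk/26$, if $c'$ is small and $C_0$ is large. By Eq.~(\ref{eq:incr}), the remaining particles therefore have an energy of at least $E+Uk|S|/26-CU|\cP|$. The mean of $|\cP|$ and $U^{-1}$ times the last term of Eq.~(\ref{eq:ims}) are both at most $C\langle N[u^2]\rangle_\Phi$. \hfill$\square$

\medskip
We now pass to world lines. Let $\mathcal W$ be the path measure of $e^{-\tau h}$. Away from the ends of the chain, it describes a walk that jumps to each neighbor at rate one. The weight
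\[
e^{2\beta E}\psi(X(-\beta))\,\psi(X(\beta))\,e^{-\int\sum_{i<j}v\,d\tau}\prod_i\mathcal W(dX_i)
\]
defines a probability $\PP$, with expectation $\EE$; we take $\beta$ larger than all the times that we use. A functional of a time slab defines an operator, which is the propagator of $H-E$ with that functional inserted. For disjoint slabs, the expectation of a product is at most the product of the norms of these operators.

Let $\ell=\lfloor\sqrt{\varepsilon/U}\rfloor$ and $T=\ell^2$, with $\varepsilon$ small. Then $\varepsilon/2\le UT\le\varepsilon$, the ratio $\Lambda/\ell$ is of order $\varepsilon^{-1/2}$, and $\ell\to\infty$ as $U\to0$. We use two standard facts about the walk. Its transition probabilities are at most $C(1+\tau)^{-1/2}$. They are at least of order $1/\ell$ at times of order $\ell^2$, even if the walk is confined to an interval of length $O(\ell)$, provided both endpoints are at a distance of order $\ell$ from its ends.

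Consider a measure, dominated by $\mathcal W$ and of mass at least $\alpha/\ell$, on confined paths with fixed endpoints and a duration between $T$ and $4T$. After normalization, its one-time probabilities are at most $C\alpha^{-1}(1+\tau')^{-1/2}$, where $\tau'$ is the time to the nearer endpoint. By the Cauchy-Schwarz inequality, the mean interaction $I$ of such a path with a density $n_x(\tau)$ obeys
\begin{equation}
\langle I\rangle\le CU\Big(\frac\ell\alpha\int d\tau\sum_xn_x(\tau)^2\Big)^{1/2},
\label{eq:bridge}
\end{equation}
where the sum covers the confining interval and its two neighbors.

Our coarse lattice is built from the cells $x_0+3j\ell+[0,2\ell)$, where $x_0$ is an arbitrary offset. Cell $j$ at the time $kT$ carries a \emph{start} vertex $(j,k)$ and an \emph{end} vertex $(j,k)$. An edge $e$ leads from the start $(j,k)$ to each of the four ends $(j',k')$ with $j'\in\{j,j+1\}$ and $k'\in\{k+1,k+2\}$. This graph is a square lattice. We put $x_e=x_0+3j\ell$ and call $[(k-1)T,(k+3)T]$ the \emph{window} of $e$. We work in a finite box $\Omega$ of edges, all with $x_e\in[L/4,3L/4]$.

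A \emph{candidate} for $e$ is a segment of a world line that joins the two cells of $e$ at their respective times and stays within $10\ell$ of $x_e$. If $k'=k+2$, it must also lie outside all cells at the intermediate time $(k+1)T$. The positions at two consecutive multiples of $T$ show whether a candidate is short, in its first half, or in its second half. Therefore, \emph{two different candidates on one world line never overlap in time}. The candidates from $x$ to $y$ have a $\mathcal W$-mass $p_e(x,y)\ge c_0/\ell$. We declare each one \emph{eligible}, independently, with the probability $c_0/[\ell p_e(x,y)]$. The eligible segments from $x$ to $y$ then have the mass $c_0/\ell$, whatever $x$ and $y$ are. Let $N_e$ be the number of eligible segments for $e$. We call $e$ \emph{crowded} if
\[
\int_{\rm window}\!d\tau\sum_{|x-x_e|\le B\ell}e^{-|x-x_e|/\Lambda}\,n_x(\tau)^2>C_1\Lambda T .
\]

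A random set $\mathcal A$ of edges is \emph{$\delta$-sparse} if $\PP(S\subset\mathcal A)\le\delta^{|S|}$ for all $S\subset\Omega$. Unions of a bounded number of such sets, and their enlargements by a bounded distance, are $\delta'$-sparse, where $\delta'\to0$ as $\delta\to0$. For the same reason, we may split the edges into a bounded number of classes and test one class at a time.

\medskip\noindent\textbf{Lemma 2.} \textit{We can choose $C_1$ depending only on $K$, and $B$ depending on $K$ and $\varepsilon$, so that the following holds. For each fixed $m$, the edges that are crowded or have $N_e<m$ form a $\delta$-sparse set, and $\delta\to0$ as $U\to0$, uniformly for large $L$.}

\medskip
\textit{Proof.} Choose the classes so that two edges of a class either have windows at least $2T$ apart, or have the same window and $|x_e-x_{e'}|>5\Lambda+3B\ell$. Let $S$ lie in one class. In each window, define $u$ from the corresponding points $x_e$. All exponents below are summed over the windows.

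By Eq.~(\ref{eq:high}), $\EE\exp[(U/8)\int\sum u\,n_x^2]\le e^{CU\Lambda T|S|}$. For large $C_1$, all the edges of $S$ are therefore crowded with a probability of at most $e^{-\varepsilon\Lambda|S|/2}$.

Call a particle \emph{usable} for $e$ if it lies within $B\ell/2$ of $x_e$ at both ends of the window. We show that the edges with fewer than $\sqrt\ell$ usable particles are sparse. Put $f^\sharp(x)=\sum_{y=x\pm1}(\cosh[f(x)-f(y)]-1)$. The Hermitian part of $e^{N[f]}He^{-N[f]}$ is at least $H-N[f^\sharp]$. Differentiating the norm of $e^{\tau N[f]/T}e^{-\tau(H-E)}\Phi$ with respect to $\tau$ thus gives
\[
\ln\|e^{N[f]}e^{-T(H-E)}\|\le\max{\rm spec}\{N[f+Tf^\sharp]-T(H-E)\}.
\]
For $f=-u^2$ we have $Tf^\sharp\le C\varepsilon u^2$, and we apply Eq.~(\ref{eq:low}) with $\varepsilon$ small. For $f=\lambda u$, with $\lambda=e^5$, we have $Tf^\sharp\le Cu$, and we apply Eq.~(\ref{eq:high}). If $0$ and $1$ denote the two ends of a window, the results are
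\begin{align}
\EE\,e^{-N_0[u^2]}&\le e^{-c\varepsilon\Lambda|S|},\label{eq:mlow}\\
\EE\,e^{\lambda N_0[u]+\lambda N_1[u]}&\le e^{C_\varepsilon\Lambda|S|}.\label{eq:mhigh}
\end{align}

Let particle $i$ go from $x_i$ to $y_i$ in the window, and put $F=\sum_iF_i$, with
\[
F_i=\ln\Big[1+\sqrt{u(x_i)u(y_i)}\,\cosh\frac{y_i-x_i}{\ell}\Big].
\]
Expand $e^F$ over subsets $\cP$ of the particles, and write each $\cosh$ as the mean of two exponentials. These exponentials conjugate $e^{-4T(H-E)}$ into an operator of norm at most $\exp\{8T|\cP|[\cosh(1/\ell)-1]\}\le\lambda^{|\cP|}$. By the Cauchy-Schwarz inequality in $\cP$, the operator defined by $e^F$ has matrix elements of modulus at most
\[
\Big\langle\prod_i[1+\lambda u(x_i)]\Big\rangle_{\Phi'}^{1/2}\Big\langle\prod_i[1+\lambda u(x_i)]\Big\rangle_{\Phi}^{1/2}
\]
between $\Phi'$ and $\Phi$. Hence $\EE\,e^{F-\lambda N_0[u]-\lambda N_1[u]}\le1$. With Eq.~(\ref{eq:mhigh}), this gives $\EE\,e^{F/2}\le e^{C_\varepsilon\Lambda|S|}$.

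Since $\Lambda\ge\ell$, we have $F_i\ge u(x_i)\ln(1+\frac12e^{|y_i-x_i|/2\ell})$. A particle that is usable for no edge has either $u(x_i)\le e^{-B\ell/4\Lambda}$ or $|y_i-x_i|\ge B\ell/4$. In both cases $u(x_i)^2\le\gamma_BF_i$, where $\gamma_B\to0$ as $B\to\infty$, uniformly in $U$. If every edge of $S$ has fewer than $\sqrt\ell$ usable particles, then $N_0[u^2]\le\sqrt\ell\,|S|+\gamma_BF$. By Eq.~(\ref{eq:mlow}) and the bound on $\EE e^{F/2}$, this has a probability of at most $2e^{-c_\varepsilon\Lambda|S|}$, once $B$ and $\ell$ are large.

It remains to bound the probability of the event $\mathcal E$ that every $e\in S$ is uncrowded, has at least $\sqrt\ell$ usable particles, and has $N_e<m$. Choose a label $i_e$ for each $e\in S$. Condition on everything except the path of $i_e$ inside the window of $e$, for each $e$. Let $\mathcal E_{\mathbf i}$ be the event that, for each $e$, the particle $i_e$ is usable, and the unchosen particles of its window neither crowd $e$ nor supply $m$ eligible segments for it.

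On $\mathcal E_{\mathbf i}$, consider the paths of $i_e$ that stay within $B\ell-1$ of $x_e$ and contain an eligible segment for $e$. Their mass is at least $\alpha_B/\ell$, whereas all paths with the same endpoints have a mass of at most $C/\ell$. Such paths do not interact with one another for different $e$. By Eq.~(\ref{eq:bridge}), their mean interaction with the other particles is at most $C_{B,\varepsilon}$. We use Jensen's inequality in the numerator of the conditional probability and $v\ge0$ in its denominator. It follows that all the $i_e$ take such paths with a probability of at least $\alpha^{|S|}$, where $\alpha>0$ does not depend on $U$. When they do, $N_e\le m$ for all $e$. A given configuration arises in this way from at most $m^{|S|}$ choices of $\mathbf i$. Therefore
\[
(\sqrt\ell)^{|S|}\,\PP(\mathcal E)\le\sum_{\mathbf i}\PP(\mathcal E_{\mathbf i})\le(m/\alpha)^{|S|}. \qquad\square
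\]

We now extract the flows. Let $w(\xi)=\cos^p(\pi\xi/2M)$ for $|\xi|<M$, and $w=0$ otherwise, with $M$ an integer. For each $e\in\Omega$, draw an independent integer $\xi_e$ with the weight $w$, and put $m_e=M+\xi_e$. If $Y_e\equiv N_e-m_e\ge n_0$, we \emph{hide} $m_e$ of the eligible segments for $e$, chosen uniformly. Otherwise we hide none and \emph{freeze} $e$. Freezing always means revealing $\xi_e$ and any hidden segments of $e$. All edges outside $\Omega$ are frozen, with $\xi_e=0$.

Forget the particle labels and cut out the hidden segments. What is left is an unordered collection of pieces, some perhaps of zero duration. We call it the \emph{background} and reveal it, together with its eligibility marks. A configuration consists of a background, a matching of the loose ends at start vertices with those at end vertices, and a hidden segment for each matched pair. By Bose symmetry, every matching occurs with the weight of its paths and marks alone. Since candidates do not overlap, the matching affects no other candidate. We freeze every edge that is crowded by the background.

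The remaining dependence on the hidden paths is removed exactly by two rounds of coin tosses, in the manner of Edwards and Sokal~\cite{es}. Split the interaction among the hidden segments as $\sum_eI_e$, sharing each term equally between the edges involved. Then $0\le I_e\le CM^2\varepsilon\le\theta$. For each $e$, toss a coin that succeeds with the probability $e^{I_e-\theta}$. A success replaces $e^{-I_e}$ by the constant $e^{-\theta}$. After a failure we freeze $e$ and the bounded number of edges that can interact with it.

The hidden paths of the unfrozen, or \emph{free}, edges now decouple, and we integrate over them at fixed endpoints. Their selection has the probability $m_e!\,Y_e!/(Y_e+m_e)!$. A free edge thus contributes $w(\xi_e)\,m_e!\,\lambda_e^{m_e}f_e$, where $\lambda_e=c_0/(\ell Y_e)$ and
\[
f_e=\frac{Y_e^{m_e}\,Y_e!}{(Y_e+m_e)!}\prod_{\rm hidden}\langle e^{-I}\rangle .
\]
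Here $I$ is the interaction of one segment with the background. Equation~(\ref{eq:bridge}) gives $\langle I\rangle\le CU\ell^{3/2}\Lambda^{1/2}\le C\varepsilon^{3/4}$. Hence
\[
1\ge f_e\ge\exp(-2M^2/n_0-CM\varepsilon^{3/4})\ge e^{-\theta}.
\]
A second coin, which succeeds with the probability $e^{-\theta}/f_e$, replaces $f_e$ by $e^{-\theta}$. After a failure we freeze $e$.

Let $q$ be the number of loose ends that are still unmatched at a vertex. There are $\prod q!/\prod_em_e!$ matchings with given $m_e$. Conditionally on the revealed data, $\xi$ is therefore an integer flow, with prescribed divergence and prescribed values on the frozen edges, whose weight is
\begin{equation}
\prod_{\rm vertices}q!\;\prod_{e\ \rm free}w(\xi_e)\,\lambda_e^{M+\xi_e}.
\label{eq:flow}
\end{equation}
Let $\mathcal A$ consist of the edges of $\Omega$ that are frozen or have $|\xi_e|>M/2$. Each coin fails with a conditional probability of at most $\theta$. The events $|\xi_e|>M/2$ are independent, and their probability tends to zero as $p\to\infty$, uniformly in $M$. By Lemma~2, with $m=n_0+2M$, our order of choices makes $\mathcal A$ $\delta$-sparse for any prescribed $\delta>0$.

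Fix a start vertex $o$ and an end vertex $o'$, with $o'$ later by a time $\tau\ge0$. For $s=0,\pm1$, let $Z_s$ be the sum of the second product in Eq.~(\ref{eq:flow}) over the flows whose divergence has been changed by $s(\delta_o-\delta_{o'})$. For $x$ and $y$ in the cells of $o$ and $o'$, define
\begin{align*}
G_+(x,y)&=\langle\psi|a_y\,e^{-\tau(H-E)}a_x^\dagger|\psi\rangle,\\
G_-(x,y)&=\langle\psi|a_y^\dagger\,e^{-\tau(H-E)}a_x|\psi\rangle .
\end{align*}
These are sums of the same positive weights over configurations in which one line begins, and one line ends, at the two insertions. Apply the same marking to these configurations; its total probability is one.

In $G_+$, keep the terms in which both insertions are endpoints of hidden segments of free edges. This adds one loose end at $o$ and one at $o'$, so the vertex factors in Eq.~(\ref{eq:flow}) can only increase. In $G_-$, keep the terms in which one loose end at $o$ and one at $o'$ are left unmatched. The sum over their choice restores the original vertex factors. For given revealed data, all other factors are the same as for $s=0$. Thus
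\begin{equation}
G_+(x,y)\ge\EE\frac{Z_+}{Z_0},\qquad\sum_{x,y}G_-(x,y)\ge\EE\frac{Z_-}{Z_0}.
\label{eq:worm}
\end{equation}

What we need about the flows is the following purely classical statement. Distances on the square lattice are measured in the maximum norm.

\medskip\noindent\textbf{Proposition.} \textit{There are absolute constants $\delta,r_1>0$ such that, for any $p\ge1$ and $\eta>0$, the following holds for all large $M$. Let $o,o'$ be at a distance $r\ge r_1$, and let $\Omega$ be the box of radius $10r$ around $o$. Suppose that $\xi$ has the conditional law (\ref{eq:flow}), with any $\lambda_e>0$, and that $\mathcal A$ is $\delta$-sparse. Then}
\begin{equation}
\EE\frac{Z_+}{Z_0}\;\EE\frac{Z_-}{Z_0}\ge\frac14\,r^{-\eta}.
\label{eq:prop}
\end{equation}

The idea is to remove the integer constraint one scale at a time. This is the strategy of Fr\"ohlich and Spencer~\cite{fs}, but we replace their complex translations by a randomized rounding, which tolerates weights of bounded support. We combine it with the real shifts of Pfister~\cite{pfister} and with a hierarchy of isolated defects of the kind used by G\'acs~\cite{gacs}.

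\medskip
\textit{Proof.} Identify the faces with $\mathbb Z^2$. Each edge separates two faces, and a divergence-free flow is the gradient $\nabla\phi$ of a function on the faces. A face is \emph{exterior} if it borders an edge outside $\Omega$. We write $Q(z,R)$ for the square of radius $R$ around $z$.

We keep track of the frozen edges, a log-concave weight $w_e$ for each free edge, and a set of \emph{charged} faces that includes the exterior. Let $\Gamma$ be the group of all $\nabla\phi$ with $\phi$ real, zero on the exterior, integer on the charged faces, and constant across frozen edges. At every stage, given the revealed data, $\xi$ will have a density proportional to $\prod w_e$ with respect to Haar measure on a coset $\xi+\Gamma$. We define $Z_s$ as the integral of $\prod w_e$ over $\xi+s\gamma+\Gamma$, where $\gamma$ is any integer unit flow from $o$ to $o'$ on the free edges. If there is no such flow, $Z_\pm=0$. Initially all faces are charged and $w_e(\xi)=w(\xi)\lambda_e^{M+\xi}$.

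Three moves preserve this structure, and their outcomes are always revealed. The first is to freeze an edge. The second is a \emph{cut} with a log-concave function $0\le\chi\le1$. With the probability $\chi(\xi_e)$ the edge stays free, and $w_e$ becomes $w_e\chi$; otherwise it is frozen.

The third move is a \emph{trial} at a charged face $z$. It uses a function $b$ with $b(z)=1$ that vanishes on all other charged faces and is constant across frozen edges. Put $f(t)=\prod_ew_e(\xi_e+t\nabla b_e)$. Only integer $t$ are allowed so far. Let $\bar f$ be the linear interpolation of $f$ between the integers. Then
\begin{equation}
\hat f(t)\equiv\sqrt{f(t-1)f(t+1)}\le\bar f(t).
\label{eq:round}
\end{equation}
Indeed, for $n\le t\le n+1$, the chord of the concave function $\ln f$ over $[t-1,t+1]$ lies below its chord over $[n,n+1]$. The exponential of the latter is at most $\bar f$.

Propose the shift $\xi\to\xi+t\nabla b$, with $t$ drawn from the density $(1-|t|)_+$. This spreads the integer weights $f(n)$ into the density $\bar f$. Accept it with the probability $\hat f(t)/\bar f(t)$. After a success, the density on each line is $\hat f$. So $z$ is no longer charged, and each $w_e(\xi)$ is replaced by $[w_e(\xi+\nabla b_e)w_e(\xi-\nabla b_e)]^{1/2}$, which is log-concave. After a failure, we keep the old $\xi$ and freeze the support of $\nabla b$. The probability of failure depends only on the values that are thereby revealed.

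Each move is a Markov kernel that can be applied to the three measures $s=0,\pm1$ and conserves the mass of each. It maps them to the three measures of the new stage, apart from some mass for $s=\pm1$, which we discard. Hence $\EE[Z_\pm/Z_0]$ cannot increase, and it suffices to prove Eq.~(\ref{eq:prop}) after any sequence of moves.

Fix a large number $J$. Call a trial \emph{smooth} if $f>0$ and $-(\ln f)''\le J^{-2}$ on $|t|\le J$. Suppose that it is smooth and $|(\ln f)'(0)|>J^{-1/2}$. Then one of the shifts $t=\pm J$, with $J$ an integer, multiplies the weight by at least $e^{\sqrt J-1/2}$. These shifts are injective, so this case has a probability of at most $2e^{1/2-\sqrt J}$. In any other smooth trial, the acceptance probability is at least $\exp(-4J^{-1/2}-4J^{-2})$. Thus a \emph{smooth failure} has a probability of at most $\epsilon_0$, given the revealed data, where $\epsilon_0\to0$ as $J\to\infty$. Whether one has occurred is known after the trial. Any $n$ prescribed trials are therefore all smooth failures with a probability of at most $\epsilon_0^n$.

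We now specify the moves. Let $R_0=1$, let $R_1$ be a large absolute constant, and let $R_{k+1}=R_k^{3/2}$ for $k\ge1$. We choose $J$ and $\delta$ after $R_1$, and $M$ last. Let $k_*$ be the largest $k$ with $R_k<r^{1/2}$, so that $R_{k_*}\ge r^{1/3}$. Put $d_k=8^{-k}M$, $M_0=M$, $M_k=M_{k-1}-d_k$, and
\[
\chi_k(\xi)=\sin^{p_k}\Big[\frac\pi2\min\Big(1,\frac{(M_k-|\xi|)_+}{d_k}\Big)\Big],
\]
with $p_0=p$ and $p_k=\lceil100\ln R_{k+1}\rceil$ for $k\ge1$. Note that $\chi_0=w$.

At level $0$, visit the faces in a fixed order. At each face $z$ that borders no frozen edge, run a trial with $b=\delta_z$.

At each level $1\le k<k_*$, first cut every free edge with $\chi_k$. Then visit the faces that are still charged, in a fixed order. Pass over $z$ if some charged face lies at a distance in $(3R_k,R_{k+1}]$ from it. Otherwise, \emph{process} $z$ as follows, for $R=4R_k,16R_k,\dots$, as long as $4R\le R_k^{5/4}$. Freeze all edges within $Q(z,R)$ and uncharge the other faces in it; their integrality now follows from that of $z$. Put
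\[
b=\big[1-{\rm dist}(\,\cdot\,,Q(z,R))/R\big]_+ ,
\]
where dist is the lattice path distance in which crossing a frozen edge costs nothing. If $b$ vanishes outside $Q(z,3R)$, run a trial with it. Stop at the first success. There are at least $\frac1{10}\ln R_k$ radii.

Faces that are processed at level $k$ are more than $R_{k+1}$ apart. Consequently, on any edge, the sum of $|\nabla b_e|$ over the successes at levels $\ge k$ is at most $3/R_k$. This bounds the later motion of $\xi_e$. It also bounds the range over which $\ln\chi_k$ is later averaged in $\ln w_e$.

We next control the curvature of $\ln w_e$. Realize the cuts through independent thresholds $\omega_{k,e}$, with $\PP(\omega_{k,e}\ge y)=\chi_k(y)$ for $y\ge0$: cut $k$ freezes $e$ if $|\xi_e|>\omega_{k,e}$. The \emph{grade} $g(e)$ is $0$ if $|\xi_e|\le M/2$ initially. Otherwise it is the least $j\ge1$ with $\omega_{j,e}\le M_j-3d_{j+1}$. The last inequality fails with the probability $\sin^{p_j}(3\pi/16)<0.56^{p_j}$. Grades are used only in the analysis and are not revealed.

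Take $M$ so large that $d_{j+1}/4\ge CJ/R_j$ for all $j\ge0$. Consider a free edge of grade $j$, at any stage after cut $j$ (at any stage if $j=0$). Evaluate $w_e$ within $d_{j+1}/4$ of the current $\xi_e$. By the bound on the shifts, every factor $\chi_i$ with $i>j$ is evaluated within $M_j-2d_{j+1}$ of the origin, where it equals one. In particular, later cuts do not freeze $e$. Every $\chi_i$ with $i\le j$ is evaluated at least $d_{j+1}$ inside its support. At a distance $y$ inside the support, $-(\ln\chi_i)''\le\pi^2p_i/4y^2$. Hence, in this range,
\begin{equation}
-(\ln w_e)''\le\kappa_j\equiv\frac{\pi^2(p_0+\dots+p_j)}{4d_{j+1}^2}.
\label{eq:curv}
\end{equation}
For large $M$, a level-$0$ trial whose four edges have grade $0$ is therefore smooth.

The \emph{defects} form decreasing sets $\cD_1\supset\dots\supset\cD_{k_*}$, all of which contain the exterior. The set $\cD_1$ also contains every face within a distance one of a face that borders $\mathcal A$ or has a smooth failure at level $0$. Call $z\in\cD_k$ \emph{isolated} if no face of $\cD_k$ lies at a distance in $(3R_k,R_{k+1}]$ from it. A nonexterior $z\in\cD_k$ belongs to $\cD_{k+1}$ if (i) it is not isolated, (ii) it borders an edge of grade greater than $k$, or (iii) it has a smooth failure at every radius of level $k$.

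The \emph{rank} of a face is the largest $k$ with $z\in\cD_k$, or $0$ if it is not a defect. Both faces of an edge of grade $j$ have a rank of at least $\min(j,k_*)$. For $1\le i<k_*$, the faces of rank $i$ are isolated. They therefore form groups of diameter at most $3R_i$ that are more than $R_{i+1}$ apart. The \emph{island} of such a face $z$ is $Q(z,R_i^{5/4})$. We need two consequences of this geometry.

First, let $R\ge R_{i+1}$. A square of side $O(R)$ contains at most $CR^2R_j^2/R_{j+1}^2=CR^2/R_j$ faces of rank $j$, for $1\le j\le i$. Summing over those of its edges whose faces have a rank of at most $i$, we get
\begin{equation}
\sum_e\kappa_{g(e)}\le CR^2\sum_{j\ge0}\frac{\kappa_j}{R_j}\le\frac{CpR^2}{M^2}.
\label{eq:count}
\end{equation}

Second, a lattice path of faces whose endpoints are a distance $D$ apart has at least
\begin{equation}
3D/4-R_{i+1}/10
\label{eq:metric}
\end{equation}
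steps outside the islands of rank at most $i$. To see this, put $\Delta_0=0$ and $\Delta_i=3R_i^{5/4}$. We prove the bound $c_iD-2\Delta_i$ by induction, with $c_0=1$. The islands of a group of rank $i$ have a total diameter of at most $\Delta_i$, and those of different groups are at least $R_{i+1}/2$ apart. Delete the part of the path between its first visit to the islands of such a group and its last visit to them, and continue from there. After $m$ deletions, $m+1$ subpaths remain, of total displacement $D'\ge D-m\Delta_i$, and $m-1\le2D'/R_{i+1}$. They have at least $c_{i-1}D'-2(m+1)\Delta_{i-1}$ steps outside the islands. Since $4\Delta_{i-1}\le\Delta_i$, we may take $c_i=c_{i-1}-3\Delta_i/R_{i+1}$. For large $R_1$, we have $c_i\ge3/4$ and $2\Delta_i\le R_{i+1}/10$.

We claim that the faces that are charged at the start of level $k$ lie in $\cD_k$. For $k=1$, such a face borders a frozen edge, and so it lies in $\cD_1$ by Eq.~(\ref{eq:curv}). Assume the claim up to level $k$. Every edge frozen up to level $k$ then either borders a face of $\cD_1$, or lies within $R_i^{5/4}$ of a face of $\cD_i$ that was processed at a level $i\le k$.

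Let $z$ be charged at the end of level $k$ and isolated in $\cD_k$. Then $z$ was processed. Edges frozen around other faces of $\cD_k$ lie either inside $Q(z,4R_k)$ or outside $Q(z,R_{k+1}/2)$. So, at each radius $R$, the frozen edges between $Q(z,R)$ and the boundary of $Q(z,4R)$ lie in islands of rank less than $k$. By Eq.~(\ref{eq:metric}), $b$ vanishes outside $Q(z,3R)$, and the trial is run. We have $|\nabla b|\le1/R$, and the edges in the support of $\nabla b$ border only faces of rank less than $k$. By Eqs.~(\ref{eq:curv}) and (\ref{eq:count}), $-(\ln f)''\le Cp/M^2\le J^{-2}$ for $|t|\le J$. All these trials were thus smooth, and all failed. Hence $z\in\cD_{k+1}$ by (iii), which proves the claim.

Defects of high rank are rare. If $z\in\cD_k$ is farther than $2R_k$ from the exterior, unfolding the definition gives a binary tree that branches at each use of (i). Each leaf is an edge of $\mathcal A$, an exceptional threshold, or one or more smooth failures. The leaves lie within $R_2+\dots+R_k\le5R_k/4$ of $z$, up to a distance two. The two branches of a node therefore have distinct leaves. For each of the three kinds of leaves, the joint probability is at most the product of the individual bounds. So the probability of a tree is at most the product of the cube roots of all these bounds. The sum of such products over the trees is at most $\Pi_k$, where $\Pi_1=C(\delta^{1/3}+\epsilon_0^{1/3})$ and
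\[
\Pi_{k+1}=9R_{k+1}^2\Pi_k^2+4(0.56)^{p_k/3}+\epsilon_0^{(\ln R_k)/30}.
\]
For small $\delta$ and $\epsilon_0$, induction gives $\PP(z\in\cD_k)\le\Pi_k\le R_k^{-8}$.

Let $\mathcal G$ be the event that $\cD_{k_*}$ misses $Q(o,8r)$ and that, for $1\le k<k_*$, no face of $\cD_k$ is within $10R_{k+1}$ of $o$ or $o'$. Then
\[
1-\PP(\mathcal G)\le Cr^{-2/3}+C\sum_{k\ge1}R_k^{-5}\le1/2 .
\]

On $\mathcal G$ we construct a real unit flow $A$ from $o$ to $o'$. Let $D(z)$ be the distance from $z$ to $\{o,o'\}$, and let ${\rm dist}'$ be the path distance in which steps within islands cost nothing. The square $Q(z,\rho)$ meets only islands whose rank $i$ satisfies $9R_{i+1}\le D(z)+\rho$. With $\rho=|z-z'|$, Eq.~(\ref{eq:metric}) gives ${\rm dist}'(z,z')\ge3\rho/4-[D(z)+\rho]/90$. Replace each of the two coordinate functions $X$ by
\[
\tilde X(z)=\min_{z'}\,[X(z')+2\,{\rm dist}'(z,z')].
\]
The resulting map $z\mapsto\tilde z$ is constant on each island and changes by at most $2$ per step. It moves $z$ by at most $D(z)/45$.

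Let $\Theta(\zeta)=(2\pi)^{-1}\arg[(\zeta-o)/(\zeta-o')]$ in the complex plane. For $|\zeta-o|\ge3r$ take its principal branch, and multiply it by a cutoff that falls linearly to zero at $|\zeta-o|=4r$. For the edge $e$ between $z$ and $z'$, let $A_e$ be the increment of $\Theta$ along the segment from $\tilde z$ to $\tilde z'$. The linear deformation of $zz'$ into this segment never meets $o$ or $o'$. So, with the appropriate orientation, $A$ has the divergence $\delta_o-\delta_{o'}$. It vanishes outside $Q(o,5r)$. It vanishes on the frozen edges inside, because these lie in islands. Moreover, $|A_e|\le C/D_e$, where $D_e\ge1/2$ is the distance from the midpoint of $e$ to $\{o,o'\}$.

These properties refer only to the revealed data. We may therefore let $A$ be the flow of least norm that has them, whenever one exists and $Q(o,8r)$ contains no charged face. Both conditions hold on $\mathcal G$. The free edges then connect $o$ to $o'$, so $\gamma$ exists. Every charged face is joined to the exterior across edges with $A_e=0$, so $A-\gamma\in\Gamma$. Thus $Z_\pm$ is the integral of $\prod w_e(\xi_e\pm A_e)$ over the original coset, and
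\[
\frac{\sqrt{Z_+Z_-}}{Z_0}\ge\Big\langle\prod_e\frac{\sqrt{w_e(\xi_e+A_e)w_e(\xi_e-A_e)}}{w_e(\xi_e)}\Big\rangle ,
\]
where the average is conditional on the revealed data.

On $\mathcal G$, an edge of grade $j$ has $|A_e|\le C/R_j\le d_{j+1}/4$. By Eq.~(\ref{eq:curv}), the product is at least $\exp(-\frac12\sum\kappa_{g(e)}A_e^2)$. In the shell $R\le D_e<2R$, every rank $i\ge1$ that occurs has $R_{i+1}\le R$. By Eq.~(\ref{eq:count}), each such shell contributes at most $Cp/M^2$ to the sum. There are $O(\ln r)$ shells, so
\[
\EE\,\frac{\sqrt{Z_+Z_-}}{Z_0}\ge\frac12\,r^{-Cp/M^2}.
\]
For large $M$, the Cauchy-Schwarz inequality gives Eq.~(\ref{eq:prop}). \hfill$\square$

\medskip
We can now prove the theorem; the constants may depend on $U$ and $\eta$ from here on. Let $x$ and $y$ be as in Eq.~(\ref{eq:main1}). The cells cover two thirds of the sites, so some offset $x_0$ puts both $x$ and $y$ in cells. Take $o$ and $o'$ in these cells, at equal times. Then $r$ is of order $|x-y|/\ell$, and $\Omega$ lies in the middle half of the chain if $|x-y|\le cL$. Here $G_+(x,y)=R_{SF}(x,y)$. Also $G_-(x',y')\le\sqrt{\langle n_{x'}\rangle\langle n_{y'}\rangle}\le C$, by Eq.~(\ref{eq:high}). Equations~(\ref{eq:worm}) and (\ref{eq:prop}) now give Eq.~(\ref{eq:main1}).

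Next, take $o$ and $o'$ in one cell at the center of the chain, with $\tau=T\lfloor cL/\ell\rfloor$. The spectral theorem gives
\[
G_\pm\le(N+1)\,e^{-\tau[E(N\pm1)-E(N)]}.
\]
By Eqs.~(\ref{eq:worm}) and (\ref{eq:prop}), $4\ell^2(N+1)^2e^{-\tau G_L^{CG}}\ge cL^{-\eta}$. This is Eq.~(\ref{eq:main2}), and the proof is complete.

The ends of the chain enter our argument only through terms that are negligible for large $L$. At weak coupling, the SF phase is therefore a property of the bulk, common to BC1, BC2, and BC3. Our value of $U_0$ is very small, and we have not tried to estimate it. We have not proved an upper bound on $R_{SF}$, the uniqueness or the universality class of the SF-MI transition, or the existence of the HI phase. For these, the evidence remains numerical and field theoretic~\cite{berg,kpmp,ejima}.

We have shown that the 1D EBHM at unit filling has quasi-long-range order and no charge gap at weak repulsion, and that the exponent in our lower bound tends to zero with $U$. This places the SF region of the phase diagrams of Ref.~\cite{kpmp}, at its weak-coupling end, on a rigorous footing in the thermodynamic limit. It also establishes that the Mott gap of the Bose-Hubbard chain opens at a nonzero repulsion. The method needs neither reflection positivity nor integrability, so it may be useful for other Bose systems with one space and one time dimension, and for Bose films at low temperature.

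\end{document}
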